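\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\OC}{\mathcal O}
\newcommand{\HC}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\rb}{\overline\rho_{\mathfrak m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Van}{Van}

\title[Torsion classes and Arthur's $SL_2$ modulo $l$]
{Torsion classes of KHT Shimura varieties, level raising and Arthur's $SL_2$ modulo $l$}
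\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boyer attached to a torsion class of degree $d-1-i$ on a Kottwitz--Harris--Taylor Shimura
variety, with $i$ maximal, and to each split place $v$, a congruent automorphic representation
with a Steinberg factor of length $i+2$ at $v$. We show that there is a single global block
behind these local ones. For every $i$ and every irreducible Galois subquotient $\sigma$ of
the torsion, the residual Galois representation contains
$\sigma\oplus\sigma(-1)\oplus\cdots\oplus\sigma(-i-1)$. There is no hypothesis on the prime,
the level, the weight or the Galois image. We deduce level raising congruences for
non-maximal $i$, with a Steinberg factor prescribed by any Frobenius eigenvalue of $\sigma$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X_I$ be a Shimura variety of Kottwitz--Harris--Taylor type over a CM field $F$, attached
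to a unitary similitude group $G$ in $d\geq2$ variables. It is smooth and projective of
dimension $d-1$. Fix a prime $l$, an irreducible algebraic representation $\xi$ of $G$, and a
lattice $V$ in the corresponding $l$-adic local system. Let $\m$ be a maximal ideal of the
unramified Hecke algebra occurring in the cohomology of $V$, and let $\rb$ be the associated
semisimple $d$-dimensional representation of $\Gal_F=\Gal(\overline F/F)$. We write $\Spl(I)$
for the set of split places prime to $l$ and to the level. Normalizations are given in
\S\ref{s:back}.

Suppose that $i\geq0$ is the largest integer for which $H^{d-1-i}(X_{I,\bar\eta},V)_\m$ has
torsion. The main theorem of Boyer's paper \cite{Boy} attaches to each $v\in\Spl(I)$ a
$\xi$-cohomological automorphic representation, congruent to $\m$ outside $v$, with local
component
\[
\St_{r}(\chi_0)\times\chi_1\times\cdots\times\chi_{d-r} \tag{$*$}
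\]
at $v$, where $r=i+2$ and the $\chi_j$ are unramified. The places are treated one at a time,
and nothing relates the characters $\chi_0$ obtained at different places.

In characteristic zero, cohomology outside the middle degree has a global cause. Arthur's
$SL_2$ is then non-trivial, and the Galois representation has the form
$\varrho\oplus\varrho(-1)\oplus\cdots\oplus\varrho(1-s)$. Emerton and Gee \cite{EG} suggested
that Arthur's conjecture has an analogue modulo $l$; see also the introduction of \cite{Kos}.
We prove this analogue for $X_I$, and we use it to extend Boyer's theorem.

An automorphic representation $\Pi$ is \emph{of type $(r,\beta)$ at $v$} if $\Pi_v$ is as in
$(*)$ and the Frobenius eigenvalues attached to the Steinberg factor are
$\beta,q_v\beta,\dots,q_v^{r-1}\beta$. When $\xi$ is not regular and $r-1$ divides $d$, one
more shape of $\Pi_v$ is allowed; see Definition \ref{d:type}.

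\begin{thm*}
Let $i\geq0$ be any integer, and let $\sigma$ be an absolutely irreducible
$\Gal_F$-subquotient of the torsion of $H^{d-1-i}(X_{I,\bar\eta},V)_\m$.
\begin{enumerate}
\item There is a representation $\tau$, possibly zero, such that
\[
\rb\simeq\sigma\oplus\sigma(-1)\oplus\cdots\oplus\sigma(-i-1)\oplus\tau .
\]
\item For every $v\in\Spl(I)$ and every eigenvalue $\alpha$ of $\sigma(\Frob_v)$, there is an
irreducible $\xi$-cohomological automorphic representation $\Pi(v,\alpha)$ which has level $I$
and is congruent to $\m$ outside $v$, and which is of type $(r,\beta)$ at $v$ with
\[
r\geq i+2,\qquad \beta\equiv q_v^{-\lceil (r-i-2)/2\rceil}\,\alpha .
\]
\item One can take $r=i+2$, and hence $\beta\equiv\alpha$, in each of the following cases:
\begin{itemize}
\item[(i)] $\sigma(1)$ is not a constituent of $\tau$;
\item[(ii)] the order of $q_v$ modulo $l$ is at most $i+1$;
\item[(iii)] $H^{d+i+1}(X_{I,\bar\eta},V)_\m$ is torsion free.
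\end{itemize}
\end{enumerate}
\end{thm*}

\noindent\textit{Remarks.}

(a) Part (1) follows from Theorem \ref{t:arthur}, which covers the modulo $l$ cohomology in
all degrees. Multiplicities are included: if $\zeta_l\in F$, then $\sigma$ occurs at least
$i+2$ times in $\rb$. In all cases $\dim\sigma\leq d/(i+2)$. The length $i+2$ is optimal, as
the example at the end of \S\ref{s:cong} shows.

(b) The closest earlier result is the version of (1) for the eigenvalues of a single Frobenius
element. It is due to Boyer \cite{Boy19} and is stated in \cite[Theorem 1.3]{Kos}; see
\cite{CS,Ngu,Liu} for related local statements. Chebotarev's theorem does not turn it into (1),
because eigenvalues do not detect constituents: every element of $SO_3$ has the eigenvalue $1$.
The global results of \cite{EG,Kos,Boy23} concern irreducible $\rb$. In that case Koshikawa
proves vanishing in degrees $<d/2$, and Boyer proves freeness when $[F(\zeta_l):F]>d$. Both
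statements follow from Theorem \ref{t:arthur}, whose main content is the description of the
reducible $\rb$ for which torsion does occur.

(c) By Poincar\'e duality, (iii) holds when $i$ is maximal for $(V,\m)$ and its dual taken
together. This is how we read the maximality hypothesis of \cite{Boy}, whose proof uses
duality. Cases (i) and (ii) require no maximality. We do not know whether $r=i+2$ can be
reached outside (i)--(iii). The second shape in Definition \ref{d:type} is absent from the
statement of \cite{Boy}. Such representations contribute to the cohomology of the Newton
strata, and we cannot exclude them when $\xi$ is not regular. No result of \cite{Boy} is used
below.

\medskip

The condition on eigenvalues in (b) makes sense for any element of the group algebra of
$\Gal_F$. The main step, in \S\ref{s:def}, is to prove it for all products
$z_1\cdots z_mg$. Here $g$ is a group element, and each $z_j$ is a polynomial in a semisimple
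element that fixes $\zeta_l$. To do so we add Taylor--Wiles places. The cohomology stays flat
along a locus cut out by a number of equations that does not depend on the number of places.
If the condition failed, this locus would have dimension zero, which contradicts Krull's
theorem. In \S\ref{s:res} the products $z_1\cdots z_m$ generate a connected reductive group,
and its highest weights separate the constituents of $\rb$. In \S\ref{s:cong} we follow
Boyer's use of the Newton strata, with the added observation that their cycle classes are
invariant under the global Galois group.

The parahoric Taylor--Wiles levels that we use are those of Thorne \cite{Tho}; see also
\cite{Whi}. Minimal complexes over the group ring are used as in Calegari--Geraghty \cite{CG}.
The idea of escaping a small residual image by deforming it goes back to Skinner--Wiles
\cite{SW}.

\section{Notations and background}\label{s:back}

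\subsection{Representations of $GL_d$}

We write $\times$ for normalized parabolic induction, $\St_t(\chi)$ for the Steinberg
representation of $GL_t$ twisted by a character $\chi$, and $\Speh_s(\pi)$ for the Speh
representation attached to $\pi$. The standard modules, which are the products of essentially
square-integrable representations, form a basis of the Grothendieck group. Tadi\'c's formula
\cite{Tad} reads
\begin{equation}\label{e:tadic}
\Speh_s(\St_t(\chi))=\sum_{w\in\mathfrak S_s}\operatorname{sgn}(w)\,
[1,w(1)+t-1]\times\cdots\times[s,w(s)+t-1].
\end{equation}
Here $[a,b]$ is the Steinberg representation with cuspidal support $\chi|\cdot|^{j-(s+t)/2}$,
$a\leq j\leq b$. It is omitted if $b=a-1$, and it is zero if $b<a-1$.

\subsection{Geometry of KHT Shimura varieties}

Let $F=EF^+$, with $E$ imaginary quadratic and $F^+$ totally real. Let $B/F$ be a division
algebra of dimension $d^2$ and $G/\Q$ the similitude group of \cite[I.7]{HT}. Its signature is
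$(1,d-1)$ at one real place and $(0,d)$ at the others. Let $G_0\subset G$ be the unitary
group.

The level $I=I_S\prod_{p\notin S}I_p$ is assumed small enough in the sense of \cite{HT}. Here
$S$ is a finite set of primes containing $l$. For $p\notin S$, either $I_p$ is hyperspecial,
or $p$ splits in $E$ and $I_p$ is maximal. Let $\Spl(I)$ be the set of places $v$ of $F$ at
which $B$ splits and which lie over a prime $p\notin S$ split in $E$. For such a place,
\[
G(\Q_p)=\Q_p^\times\times GL_d(F_v)\times\prod_{v'\neq v}(B_{v'}^{op})^\times ,
\]
where $v'$ runs over the places above $v|_E$ and the first factor is the similitude.

Let $L/\Q_l$ be a finite extension, with ring of integers $\OC$, uniformizer $\lambda$ and
residue field $k$. We enlarge $L$ whenever convenient. The sheaf $V$ is defined by an
$I_l$-stable $\OC$-lattice in $\xi$, and $\overline V=V/\lambda$. Frobenius elements are
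geometric, and they correspond to uniformizers under class field theory. We write $\omega$ for
the cyclotomic character modulo $l$, so that $\omega(\Frob_v)=q_v^{-1}$.

For $v\in\Spl(I)$, the variety $X_I$ has a smooth projective model over $\OC_{F_v}$. The model
carries a one-dimensional Barsotti--Tate $\OC_{F_v}$-module $\mathcal G$ of height $d$. Let
$X^{\geq r}$ and $X^{=r}$ be the loci in the geometric special fibre where the connected part
of $\mathcal G$ has height $\geq r$ and exactly $r$. Both are smooth of pure dimension $d-r$
\cite[III.4]{HT}. By \cite{Ito}, $X^{\geq r+1}$ is the zero scheme in $X^{\geq r}$ of a section
of $\mathcal L^{q_v^r-1}$, where $\mathcal L=(\operatorname{Lie}\mathcal G)^\vee$, and $X^{=r}$
is affine. We identify the cohomology of $X^{\geq1}$ with that of the geometric generic fibre
$X_{I,\bar\eta}$.

\subsection{Hecke algebras and Galois representations}\label{s:hecke}

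Let $\T=\bigotimes_{p\notin S}\OC[I_p\backslash G(\Q_p)/I_p]$. For $v\in\Spl(I)$, let $\T^v$ be
the subalgebra obtained by omitting the factor $GL_d(F_v)$. Let $T_{v,j}$ be the double coset
of $\operatorname{diag}(\varpi_v^{-1}1_j,1_{d-j})$, and let $c_v$ be the coset of
$q_v^{-1}\in\Q_p^\times$. Put
\[
P^0_v(X)=\sum_{j=0}^d(-1)^jq_v^{j(j-1)/2}T_{v,j}X^{d-j},\qquad P_v(X)=c_v^d\,P_v^0(X/c_v).
\]

Let $\Pi$ be a cohomological automorphic representation of $G$. We use the following facts
from \cite[VI.1, VI.2, VII.1]{HT} and \cite{MW}. In both, $v\nmid l$ is a place at which $B$
splits and which lies over a prime split in $E$.
\begin{itemize}
\item There is a semisimple $\rho^0_\Pi:\Gal_F\to GL_d(\overline\Q_l)$ whose restriction to
each such $v$ corresponds, up to semisimplification, to $\Pi_v^\vee\otimes|\det|^{(1-d)/2}$.
\item There is an integer $s$, the degeneracy depth of $\Pi$, such that each $\Pi_v$ is
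$\Speh_s$ of an essentially tempered representation. If the weight is regular, then $s=1$.
\end{itemize}
Twisting $\rho_\Pi^0$ by a character, which comes from the central character of $\Pi$, gives a
representation $\rho_\Pi$ in which $\Frob_v$ has characteristic polynomial $P_v$ for almost
all $v\in\Spl(I)$.

Let $\m\subset\T$ be a maximal ideal with residue field $k$ in the support of
$H^*(X_{I,\bar\eta},\overline V)$. There is a semisimple $\rb$ such that
$\det(X-\rb(\Frob_v))=P_v \bmod\m$ for almost all $v\in\Spl(I)$; see \cite{Sch},
\cite[6.3.1]{CS} and \cite[\S2]{Kos}. With this normalization, the trivial representation
gives $1\oplus\omega^{-1}\oplus\cdots\oplus\omega^{1-d}$.

\subsection{Cohomology groups in characteristic zero}

Fix $v\in\Spl(I)$. In this subsection $\Pi$ has non-zero invariants under the level $I^v$
outside $v$. For an unramified character $\chi$, put
$\beta_r(\chi)=c_v(\Pi)\,q_v^{(d-r)/2}\chi(\varpi_v)^{-1}$.

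\begin{defin}\label{d:type}
For $2\leq r\leq d$, we say that $\Pi$ is \emph{of type $(r,\beta)$ at $v$} if $\Pi_v$ is
isomorphic to
\[
\St_r(\chi_0)\times\chi_1\times\cdots\times\chi_{d-r}
\quad\text{or}\quad
\Speh_{r-1}\bigl(\St_2(\chi_0)\times\chi_1\times\cdots\times\chi_{g-2}\bigr),\quad d=(r-1)g,
\]
with unramified characters $\chi_j$, and if $\beta=\beta_r(\chi_0)$.
\end{defin}

The two shapes agree for $r=2$. For $r>2$ the second one does not occur in regular weight. Put
\begin{align*}
\mathcal V_r&=\operatorname{coker}\bigl(H^{d-r}(X^{\geq r-1},V_L)\to H^{d-r}(X^{\geq r},V_L)\bigr),\\
\mathcal V'_r&=\ker\bigl(H^{d-r}(X^{\geq r},V_L)\to H^{d-r+2}(X^{\geq r-1},V_L)(1)\bigr).
\end{align*}
Since $X^{=r-1}$ is affine, the restriction map here is injective and the Gysin map is
surjective.

\begin{propo}\label{p:char0}
Let $(\theta,\beta)$ be a system of eigenvalues of $(\T^v,\Frob_v)$ on $\mathcal V_r$ or on
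$\mathcal V_r'$. Then $\theta$ is the eigensystem of a $\xi$-cohomological representation
$\Pi$ with non-zero $I^v$-invariants, which is of type $(r,\beta)$ at $v$.
\end{propo}

\begin{proof}
Define linear maps $\st_r$ from the Grothendieck group of $GL_d(F_v)$ to formal sums of
Frobenius eigenvalues, as follows. For $r\geq2$, the map $\st_r$ sends the standard module
$\St_r(\chi_0)\times\chi_1\times\cdots\times\chi_{d-r}$, with unramified $\chi_j$, to
$[\beta_r(\chi_0)]$. The map $\st_1$ sends an unramified $\chi_1\times\cdots\times\chi_d$ to
$\sum_j[\beta_1(\chi_j)]$. All other standard modules go to zero.

Let $e(\Pi)$ be the multiplicity of $\Pi^\infty$ in the alternating sum of the cohomology of
the tower. Apply the second basic identity \cite[Theorem V.5.4]{HT} to the trivial
representation of the division algebra, and compute the Jacquet modules of standard modules
(compare \cite[\S3.6]{Boy10}). This gives
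\[
d\,[H^*_c(X^{=r},V_L)]=(-1)^{r-1}\sum_{\Pi^\infty}e(\Pi)\,[(\Pi^{\infty,v})^{I^v}]\otimes
(\st_r+\st_{r+1})(\Pi_v).
\]
Summing over the strata, we get
\begin{equation}\label{e:euler}
d\,[H^*(X^{\geq r},V_L)]=(-1)^{r-1}\sum_{\Pi^\infty}e(\Pi)\,[(\Pi^{\infty,v})^{I^v}]\otimes
\st_r(\Pi_v).
\end{equation}
We count weights relative to that of $V_L$. By purity, the terms of weight $j$ in
\eqref{e:euler} make up $H^j$.

Write $\Pi_v=\Speh_s(\pi_1)\times\cdots\times\Speh_s(\pi_n)$, with $\pi_a$ essentially
square-integrable. If $\st_r(\Pi_v)\neq0$, then each $\pi_a$ is some $\St_t(\chi)$ with $\chi$
unramified.

Suppose that every $t$ equals $1$. Then \eqref{e:tadic} gives
\[
(-1)^{r-1}\st_r(\Pi_v)=\sum_a\sum_{c=0}^{s-r}[q_v^c\beta_a],
\]
where the $\beta_a$ have weight $d-s$ and do not depend on $r$. Hence $\Pi$ contributes
equally to $H^{d-r}(X^{\geq r-1})$, to $H^{d-r}(X^{\geq r})$ and to
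$H^{d-r+2}(X^{\geq r-1})(1)$. It does not contribute to $\mathcal V_r$ or $\mathcal V'_r$.

If $t\geq2$, the first segment in every term of \eqref{e:tadic} has length at least $2$. So at
most one $\pi_a$ has $t\geq2$. For this factor, the other segments have length at most $1$
exactly when $w(j)\leq j+1-t$ for all $j\geq2$. This forces either $s=1$ and $r=t$, or $t=2$,
$w(1)=s$ and $r=s+1$. Thus $\Pi$ is of type $(r,\beta)$ and $\st_r(\Pi_v)=\pm[\beta]$, where
$\beta$ has weight $d-r$. Such a $\Pi$ contributes only to the middle cohomology of
$X^{\geq r}$, and to no other closed stratum. The proposition follows.
\end{proof}

\section{Deformation of the cohomology modulo $l$}\label{s:def}

Fix $1\leq h\leq d$. Let $P$ be a monic polynomial of degree $d$ over a commutative ring, and
let $q$ be an element of that ring. Define polynomials $R_a(P,q;Z)$ by
\[
P(X)\equiv\sum_{a=0}^{h-1}R_a(P,q;Z)X^a \pmod{(X-Z)(X-qZ)\cdots(X-q^{h-1}Z)}.
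\]
If $Z$ has weight $1$ and the coefficient of $X^{d-j}$ in $P$ has weight $j$, then $R_a$ is
isobaric of weight $d-a$.

\subsection{The congruence relation below the middle degree}

We need the result of Boyer quoted in Remark (b) as an identity between operators, with an
exponent that does not depend on the level.

\begin{propo}\label{p:ES}
Let $v\in\Spl(I)$ with $F_v=\Q_p$. Let $W$ be the local system attached to a finite
$\OC$-module with a continuous action of $I^p$. On $H^{d-h}(X_{I,\bar\eta},W)$ we have
\[
P_v(\Frob_v)^d=0,\qquad R_a(P_v,p;\Frob_v)^d=0\quad(0\leq a<h).
\]
\end{propo}

\begin{proof}
The operator $c_v^jT_{v,j}$ comes from the correspondence that classifies subgroups of order
$p^j$ of $\mathcal G[p]$. This is a parahoric model of Drinfeld type. It is regular and finite
over the smooth model, hence flat over it. Traces for finite flat maps commute with base
change, and they depend only on the multiplicities in the geometric fibres
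\cite[XVII, 6.2]{SGA}. The strata are stable under isogenies. So these operators act on the
spectral sequence of the Newton stratification.

We compute them on $H^*_c(X^{=r},W)$. We may pass to the perfection of $X^{=r}$, over which
$\mathcal G=\mathcal G^0\times\mathcal G^{et}$. At a geometric point, a subgroup of order $p^j$
is the product of the kernel of the $a$-th power of Frobenius and an \'etale subgroup of order
$p^b$, with $a+b=j$. To find its multiplicity, lift the point to characteristic zero and use
flatness. The multiplicity is then the number of subspaces of $\mathbb F_p^d$ that meet
$\mathbb F_p^r$ in dimension $a$ and have a given $b$-dimensional image in
$\mathbb F_p^{d-r}$. This number is $p^{(r-a)b}\binom ra_p$, where $\binom ra_p$ is the
Gaussian binomial coefficient.

Dividing by the kernel of Frobenius, with similitude $p^{-1}$, is the Frobenius endomorphism
of the special fibre \cite[IV.1]{HT}. Therefore
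\[
c_v^jT_{v,j}=\sum_{a+b=j}p^{(r-a)b}\binom ra_p\,U_b\Frob_v^a .
\]
Here $U_b$ is the operator defined by the \'etale subgroups of order $p^b$. It is defined over
$\mathbb F_p$, so it commutes with $\Frob_v$. By the $p$-binomial theorem,
\[
P_v(X)=\prod_{c=0}^{r-1}(X-p^c\Frob_v)\cdot\sum_{b=0}^{d-r}(-1)^bp^{b(b-1)/2+rb}\,U_bX^{d-r-b}
\quad\text{on }H^*_c(X^{=r},W).
\]
So $P_v(\Frob_v)$ and the $R_a(P_v,p;\Frob_v)$ vanish on this group when $r\geq h$. When
$r<h$ we have $H^{d-h}_c(X^{=r},W)=0$, since $X^{=r}$ is smooth and affine of dimension $d-r$.
There are $d$ strata, which gives the exponent $d$.
\end{proof}

\subsection{Taylor--Wiles places}

Let $N\geq3$. Let $w\in\Spl(I)$ satisfy $F_w=\Q_p$ and $p\equiv1\bmod l^N$, and fix the square
root of $p$ in $\Z_l$ that is closest to $1$. Fix $1\leq n\leq d$. Let $K=GL_d(\Z_p)$, and let
$K_0\subset K$ be the standard parahoric subgroup of type $(n,d-n)$. Let $\Delta_w$ be the
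quotient of order $l^N$ of $\mathbb F_p^\times$. Let $K_1$ be the kernel of the map
$K_0\to\Delta_w$ given by the determinant of the first block. Put
\[
\mathcal A_w=\Z_l[x_1^{\pm1},\dots,x_d^{\pm1}]^{\mathfrak S_d}\ \subset\
\mathcal B_w=\Z_l[x_1^{\pm1},\dots,x_d^{\pm1}]^{\mathfrak S_n\times\mathfrak S_{d-n}} .
\]
These are the spherical Hecke algebras of $GL_d$ and of its Levi subgroup
$GL_n\times GL_{d-n}$, normalized by $P^0_w(X)=\prod_a(X-x_a)$.

For every smooth $\Z_l[GL_d(\Q_p)]$-module $\pi$, the algebra $\mathcal B_w[\Delta_w]$ acts on
$\pi^{K_1}$ by Hecke operators, compatibly with the normalized Jacquet functor. This action
restricts to an action of $\mathcal B_w$ on $\pi^{K_0}$; see \cite[\S7]{BK}, \cite[II]{Vig} and
\cite[\S5]{Whi}. No condition on $l$ is needed. Indeed, the double coset of
$\operatorname{diag}(p1_n,1_{d-n})$ is invertible in the pro-$p$ Iwahori--Hecke algebra over
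$\Z[1/p]$. It commutes there with the characteristic functions of $K_0$ and $K_1$, so it is
also invertible at these two levels.

\begin{lemma}\label{l:para}
The kernel and cokernel of $\Phi:\mathcal B_w\otimes_{\mathcal A_w}\pi^K\to\pi^{K_0}$ are
killed by $\delta'=\prod_{a\leq n<b}(x_a-px_b)$.
\end{lemma}

\begin{proof}
Let $\iota:\pi^K\to\pi^{K_0}$ be the inclusion and $\tr:\pi^{K_0}\to\pi^K$ the trace. Put
$\delta=\prod_{a\leq n<b}(x_a-x_b)$. For $f\in\mathcal B_w$, let $\partial(f)\in\mathcal A_w$
be the sum of the translates of $f/\delta$ over
$\mathfrak S_d/(\mathfrak S_n\times\mathfrak S_{d-n})$. The $\mathcal A_w$-module
$\mathcal B_w$ is free, and the pairing $\partial(ff')$ is perfect. This is Poincar\'e duality
for a Grassmann bundle. Choose dual bases $(f_j)$ and $(f_j^*)$. We claim that $\iota$ is
$\mathcal A_w$-linear and that
\[
\tr\circ f\circ\iota=\partial(f\delta'),\qquad
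\sum_jf_j\circ\iota\circ\tr\circ f_j^*=\delta'.
\]

These are identities in torsion free modules of double cosets. So it is enough to check them
on unramified principal series in general position over $\overline\Q_l$. There, linearity is
clear, and the first identity is Macdonald's formula \cite[Theorem 5.6.1]{HKP}. It shows that
$\Phi$ is injective, hence bijective by a count of dimensions. The second identity then holds
because it holds on each vector $f\iota(y)$, by the first.

Now for any $\pi$, put $\Psi(y)=\sum_jf_j\otimes\tr(f_j^*y)$. Then both $\Phi\Psi$ and
$\Psi\Phi$ equal $\delta'$.
\end{proof}

Let $Q$ be a finite set of such places, with distinct residue characteristics. We assume that
$P_w\bmod\m$ is the characteristic polynomial of $\rb(\Frob_w)$ and that it splits over $k$.
For each $w\in Q$ choose a root $\alpha_w$, and take for $n=n_w$ its multiplicity. Let
$I_1\subset I_0\subset I$ be the levels obtained by putting $K_1$, respectively $K_0$, at each
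$w\in Q$. Put
\[
\Delta=\prod_{w\in Q}\Delta_w,\qquad
\T_Q=\T\otimes_{\bigotimes\mathcal A_w}\textstyle\bigotimes\mathcal B_w .
\]
Let $\m_Q$ be the maximal ideal of $\T_Q$ over $\m$ at which
$\prod_{a\leq n_w}(X-c_wx_a)=(X-\alpha_w)^{n_w}$ for all $w$. At $\m_Q$ the elements
$\delta\equiv\delta'$ are units, so $\T_Q$ is \'etale over $\T$ there, with residue field $k$.

Take global sections of the Godement resolution of $\overline V$, truncate in degree $2d-2$,
and pass to the limit over the level outside $S$. This gives a complex $\mathcal C$ of smooth
representations of $G(\mathbb A^{\infty,S})$, with a commuting action of $\Gal_F$, whose
invariants compute the cohomology at each level. The terms of $\mathcal C^{I_1}$ are free over
$k[\Delta]$, because $X_{I_1}\to X_{I_0}$ is a $\Delta$-torsor. For the truncated term this
uses $H^{2d-1}(X_{I_0,\bar\eta},\overline V)=0$.

Put $C=(\mathcal C^{I_1})_{\m_Q}$. The norm identifies $C\otimes_{k[\Delta]}k$ with
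$(\mathcal C^{I_0})_{\m_Q}$. Lemma \ref{l:para} therefore gives $\Gal_F$-equivariant
isomorphisms
\begin{equation}\label{e:control}
H^j(C\otimes_{k[\Delta]}k)\simeq H^j(X_{I,\bar\eta},\overline V)_\m .
\end{equation}
In particular, $C$ is homotopy equivalent to a minimal complex of free $k[\Delta]$-modules
whose ranks $b_j=\dim_kH^j(X_{I,\bar\eta},\overline V)_\m$ do not depend on $Q$ or $N$.

Choose a generator $u_w$ of $\Delta_w$. Choose $\gamma_w\in\Gal_{F_w}$ whose image in
$\Gal_{F_w}^{ab}=p^{\widehat\Z}\times\Z_p^\times$ has the prime-to-$l$ part of $p$ as first
component and a lift of $u_w^{-1}$ as second component. Determinants are meant in the sense of
Chenevier \cite{Che}.

\begin{propo}\label{p:det}
There is an integer $M$, depending only on $d$ and $\#Q$, with the following property. Let $A$
be a finite local $k[\Delta]$-algebra with residue field $k$. Let
$\HC=H^{d-h}(C\otimes_{k[\Delta]}A)$, and let $\T_\HC\subset\End_A(\HC)$ be the $A$-algebra
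generated by $\T_Q$. Then there are an ideal $\mathfrak n\subset\T_\HC$ with $\mathfrak n^M=0$
and a continuous $d$-dimensional determinant $D$ of $\Gal_F$, with values in
$\T_\HC/\mathfrak n$, such that $D(X-\Frob_v)=P_v(X)$ for almost all $v\in\Spl(I)$ and
\[
D(X-\gamma_w)=(X-\alpha_wu_w)^{n_w}\prod_{\beta\neq\alpha_w}(X-\beta)\qquad(w\in Q).
\]
The product is over the other eigenvalues of $\rb(\Frob_w)$, with their multiplicities.
\end{propo}

\begin{proof}
Shrink $I_1^l$ at one auxiliary prime to a normal subgroup $K^l$ contained in a principal
congruence subgroup of level at least $3$. Let $\T^0$ be the $\Z_l$-algebra generated by the
$\mathcal B_w[\Delta_w]$ and by the $T_{v,j}$, for $v$ prime to the auxiliary prime and to the
residue characteristics of $Q$. These are Hecke operators of $G_0$.

We use \cite[Theorem 4.3.1]{Sch}. It gives a finite sum $\mathcal S$ of spaces of classical
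holomorphic forms, of tame level $K^l$ and of large weight, whose annihilator
$\mathfrak a\subset\T^0$ kills
$\varinjlim_{K_l}H^*(X_{K^lK_l,\bar\eta},\mathbb F_l)$. That theorem is stated for subgroups of
a symplectic group, such as $G_0$. It applies here because our tower is a union of
$\T^0$-stable towers for $G_0$, finitely many up to the action of $I_l$. The forms in
$\mathcal S$ generate cohomological automorphic representations $\Pi$ of $G$.

The Hochschild--Serre spectral sequence shows that $\mathfrak a^{2d-1}$ kills $H^*(C)$. The
spectral sequence for $-\otimes_{k[\Delta]}A$ then shows that $\mathfrak a^{(2d-1)^2}$ kills
$\HC$. As a $\T^0$-module, $\mathcal S$ is a direct sum of modules
$\bigotimes_{w\in Q}\Pi_w^{K_1}$, each of dimension at most $(d!)^{\#Q}$. So we may take
$M=(2d-1)^2(d!)^{\#Q}$, and $\mathfrak n$ generated by the image of $\sqrt{\mathfrak a}$.

By Chebotarev's theorem, the $\rho^0_\Pi$ define a determinant $D^0$ with values in the reduced
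finite flat $\Z_l$-algebra $\T^0/\sqrt{\mathfrak a}$ \cite[Example 2.32]{Che}. Consider a
$\overline\Q_l$-point of this algebra, and let $\psi$ be its restriction to $\Delta_w$. The
corresponding eigenvector is non-zero in the Jacquet module of $\Pi_w$. So $\Pi_w$ has
cuspidal support $\chi_1,\dots,\chi_d$ with $x_a=p^{(d-1)/2}\chi_a(p)^{-1}$, where $\chi_a$
restricts on $\Z_p^\times$ to $\psi$ if $a\leq n_w$ and to $1$ otherwise. By local-global
compatibility, on each local factor of the algebra we have
\[
D^0(X-\gamma_w)=\prod_{a\leq n_w}\bigl(X-[\bar x_a]u_w\bigr)\prod_{a>n_w}\bigl(X-[\bar x_a]\bigr),
\]
where the brackets denote Teichm\"uller lifts.

Finally, the central torus $\operatorname{Res}_{E/\Q}\mathbb G_m$ of $G$ acts on $\HC$ through
a ray class group of $E$. Class field theory gives a character
$\theta:\Gal_F\to\T_\HC^\times$ with $\theta(\Frob_v)=c_v$. It is unramified at $w\in Q$,
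because the level contains the similitude factor $\Z_p^\times$. Hence $\theta(\gamma_w)$ is the
class of $c_w$ in $k^\times$. We take $D=D^0\otimes\theta$.
\end{proof}

\subsection{From the Galois group to its group algebra}

Put $H=H^{d-h}(X_{I,\bar\eta},\overline V)_\m$, and assume $H\neq0$. Let $\Gamma$ be the finite
image of $\Gal_F$ acting on $\rb\oplus H\oplus\omega$. Let $\Sigma\subset\Gamma$ be the set of
elements of $\ker\omega$ of order prime to $l$.

\begin{defin}
Let $q\in k^\times$. An element $z\in\bar k[\Gamma]$ is \emph{$q$-chained} if, for every
eigenvalue $\beta$ of $z$ on $H\otimes\bar k$, the polynomial $\prod_{c=0}^{h-1}(X-q^c\beta)$
divides $\det(X-\rb(z))$.
\end{defin}

Equivalently, each $R_a(\det(X-\rb(z)),q;z)$ is nilpotent on $H\otimes\bar k$. This is a
Zariski closed condition on $z$. By Proposition \ref{p:ES} and Chebotarev's theorem, each
$g\in\Gamma$ is $\omega(g)^{-1}$-chained.

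\begin{propo}\label{p:key}
Let $s_1,\dots,s_m\in\Sigma$, $z_j\in\bar k[s_j]$ and $g\in\Gamma$. Then $z_1\cdots z_mg$ is
$\omega(g)^{-1}$-chained.
\end{propo}

\begin{proof}
Put $q=\omega(g)^{-1}$. Let $n_0$ be the prime-to-$l$ part of $\#\Gamma$, and assume that $k$
contains the $n_0$-th roots of unity.

\smallskip\noindent\emph{Step 1: reduction to a curve.}
Each element of $\bar k[s]$ is a product of elements $1+(y-1)\epsilon$, where $y\in\bar k$ and
$\epsilon$ is the projector attached to an eigenvalue of $s$. So we may assume that
$z_j=1+(y_j-1)\epsilon_j$, with $\epsilon_j$ attached to an eigenvalue $\alpha_j$ of $s_j$. We
may also assume that $\alpha_j$ is an eigenvalue of $\rb(s_j)$. Otherwise $\epsilon_j$ kills
both $\rb$ and $H$, because $s_j$ is $1$-chained.

The curves $Y\mapsto(Y^{e_1},\dots,Y^{e_m})$, with $e_j\geq0$, have Zariski dense union. So it
is enough to fix the $e_j$ and to treat
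\[
z(Y)=\prod_{j=1}^m\bigl(1+(Y^{e_j}-1)\epsilon_j\bigr)\cdot g .
\]
Put $e=\sum e_j$. Suppose, for a contradiction, that for some $a$ the element
\[
\overline U(Y)=R_a\bigl(\det(X-\rb(z(Y))),q;z(Y)\bigr)\in\End(H)[Y]
\]
is not nilpotent.

\smallskip\noindent\emph{Step 2: a flat deformation of $H$.}
Put $b=b_{d-h}(b_{d-h-1}+b_{d-h+1})$. Let $M$ be the constant of Proposition \ref{p:det} for
$\#Q=m(b+1)$. Choose a power $l^c\geq d^2$ with $l^c\equiv1\bmod n_0$, and put
\[
\Van(y)=\prod_{0\leq\mu<\mu'\leq d^2e}(y^{\mu'}-y^{\mu}).
\]
The series $\Van((1+t)^{l^cn_0})^M\in k[[t]]$ is non-zero. Let $\kappa$ be its order of
vanishing. All these constants have been chosen before $N$ and $Q$. Now choose $N\geq3$ with
$l^N>\kappa$.

The image of $\Gal_{F(\zeta_{l^N})}$ is a normal subgroup of $\ker\omega\subset\Gamma$ whose
index is a power of $l$. It therefore contains $\Sigma$. By Chebotarev's theorem we can choose
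Taylor--Wiles places
\[
Q=\{w_{\nu,j}:0\leq\nu\leq b,\ 1\leq j\leq m\}
\]
and decomposition groups such that $\Frob_{w_{\nu,j}}$ maps to $s_j$. We take $\alpha_j$ as the
chosen eigenvalue at $w_{\nu,j}$. Then $\gamma_{\nu,j}=\gamma_{w_{\nu,j}}$ also maps to $s_j$.

Map $k[\Delta]$ to $\Lambda=k[[t_0,\dots,t_b]]/(t_0^{l^N},\dots,t_b^{l^N})$ by
$u_{w_{\nu,j}}\mapsto(1+t_\nu)^{e_j}$. In a minimal model of $C$, consider the two
differentials adjacent to degree $d-h$. Their $b$ matrix entries generate a proper ideal $J$
of $\Lambda$. Put $A=\Lambda/J$ and $\HC=H^{d-h}(C\otimes_{k[\Delta]}A)$. Both differentials
vanish over $A$. So $\HC$ is free over $A$, and $\HC\otimes_Ak=H$ by \eqref{e:control}.

Let $\mathfrak n$ and $D$ be as in Proposition \ref{p:det}, and put $R=\T_\HC/\mathfrak n$. Let
$\mathcal E\subset\End_A(\HC)$ be the ring generated by $\T_\HC$ and $\Gal_F$. Then
$\mathcal E/\mathfrak n\mathcal E$ is a quotient of $R[\Gal_F]$. The module $\HC$ is a
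localization of the cohomology of $X_{I_0}$ with coefficients in the local system
$\overline V\otimes A$. Proposition \ref{p:ES} and Chebotarev's theorem therefore give, for
every $x\in\Gal_F$,
\begin{equation}\label{e:rel}
D(X-x)|_{X=x}^{\,d}=0,\qquad R_a\bigl(D(X-x),\omega(x)^{-1};x\bigr)^d=0
\qquad\text{in }\mathcal E/\mathfrak n\mathcal E .
\end{equation}

\smallskip\noindent\emph{Step 3: interpolation of group elements.}
Let $\mathfrak K\subset R[\Gal_F]$ be the two-sided ideal of those elements of $\ker D$ that
vanish in $\mathcal E/\mathfrak n\mathcal E$. Fix $\nu$ and $j$, and write
$\gamma=\gamma_{\nu,j}$ and $\psi=(1+t_\nu)^{e_j}$. Put
$f(X)=(X-\alpha_j\psi)\prod_\beta(X-\beta)$, where $\beta$ now runs over the distinct
eigenvalues of $\rb(s_j)$ other than $\alpha_j$.

The polynomial $D(X-\gamma)$ divides $f^d$. By the Cayley--Hamilton theorem for determinants
\cite[Lemma 1.21]{Che} and by \eqref{e:rel}, the ideal $\mathfrak K$ contains
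\[
f(\gamma)^{l^c}=(\gamma^{l^c}-\alpha_j\psi^{l^c})\prod_\beta(\gamma^{l^c}-\beta).
\]
The roots on the right are distinct modulo the maximal ideal of $A$. Put
\[
\epsilon_{\nu,j}=\prod_\beta\frac{\gamma^{l^c}-\beta}{\alpha_j\psi^{l^c}-\beta}\in A[\Gal_F],
\qquad y_\nu=(1+t_\nu)^{l^cn_0}.
\]
Since $\alpha_j^{n_0}=\beta^{n_0}=1$, Lagrange interpolation gives
\[
\gamma^{l^cn_0\mu}\equiv1+(y_\nu^{\mu e_j}-1)\epsilon_{\nu,j}\pmod{\mathfrak K}
\qquad(\mu\geq0).
\]
Modulo the maximal ideal of $A$, the element $\epsilon_{\nu,j}$ acts on $\rb\oplus H$ as
$\epsilon_j$.

Lift $g$ to $\tilde g\in\Gal_F$, and put
\[
z_\nu(Y)=\prod_{j=1}^m\bigl(1+(Y^{e_j}-1)\epsilon_{\nu,j}\bigr)\cdot\tilde g .
\]
For every $\mu\geq0$, the element $z_\nu(y_\nu^\mu)$ is congruent modulo $\mathfrak K$ to
$\prod_j\gamma_{\nu,j}^{l^cn_0\mu}\cdot\tilde g$. This is an element of $\Gal_F$ on which
$\omega$ takes the value $q^{-1}$.

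\smallskip\noindent\emph{Step 4: the contradiction.}
Consider
\[
U_\nu(Y)=R_a\bigl(D(X-z_\nu(Y)),q;z_\nu(Y)\bigr)\in(\mathcal E/\mathfrak n\mathcal E)[Y].
\]
It has degree at most $de$. By \eqref{e:rel} and Step 3, $U_\nu^d$ vanishes at
$Y=y_\nu^\mu$ for $0\leq\mu\leq d^2e$. Cramer's rule gives $\Van(y_\nu)U_\nu^d=0$. For a lift
$\widetilde U_\nu\in\mathcal E[Y]$ of $U_\nu$, we deduce
\[
\Van(y_\nu)^M\,\widetilde U_\nu^{\,dM}=0\quad\text{in }\End_A(\HC)[Y].
\]

The image of $\widetilde U_\nu$ in $\End(H)[Y]$ agrees with $\overline U$ modulo the nilpotent
ideal that the maximal ideal of $\T_\HC$ generates in the image of $\mathcal E[Y]$. So this
image is not nilpotent. As $\HC$ is free, some coefficient of some matrix entry of
$\widetilde U_\nu^{\,dM}$ is then a unit of $A$. It follows that $\Van(y_\nu)^M=0$ in $A$. That
is, $t_\nu^\kappa=0$ in $A$, for every $\nu$.

Lift the $b$ generators of $J$ to $k[[t_0,\dots,t_b]]$, and let $\widetilde J$ be the proper
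ideal that they generate. Put $\mathfrak b=(t_0^\kappa,\dots,t_b^\kappa)$. Since
$l^N>\kappa$, we have shown that
$\mathfrak b\subset\widetilde J+(t_0,\dots,t_b)\mathfrak b$. By Nakayama's lemma,
$\mathfrak b\subset\widetilde J$. So $\widetilde J$ has $b$ generators and height $b+1$. This
contradicts Krull's theorem.
\end{proof}

\section{The residual Galois representation}\label{s:res}

We keep $\Gamma$ and $\Sigma$ as above. Let $\Gamma_1$ be the normal subgroup of $\Gamma$
generated by $\Sigma$, so that $\ker\omega/\Gamma_1$ is an $l$-group. Let $W_1,\dots,W_n$ be
the irreducible $\bar k$-representations of $\Gamma_1$. For $s\in\Sigma$, the group
$\bar k[s]^\times$ is a torus containing $s$. Let
\[
\mathbf G\subset\prod_aGL(W_a)
\]
be the subgroup generated by the images of these tori. It is closed and connected, and it is
normalized by $\Gamma$. It acts on every semisimple representation of $\Gamma$, because the
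restriction of such a representation to $\Gamma_1$ is semisimple.

\begin{lemma}\label{l:group}
The group $\mathbf G$ is reductive, each $W_a$ is irreducible under $\mathbf G$, and
$\mathbf G$ contains the centre $\mathbb G_m^n$ of $\prod_aGL(W_a)$.
\end{lemma}

\begin{proof}
The group $\mathbf G$ contains the image of $\Gamma_1$, so the $W_a$ are irreducible. Their sum
is faithful, so $\mathbf G$ is reductive. By Schur's lemma its centre lies in
$\mathbb G_m^n$. It remains to show that the characters $\det W_a$ of $\mathbf G$ are linearly
independent, since the centre then has dimension $n$.

Suppose that $\prod_a(\det W_a)^{m_a}=1$. Let $\epsilon$ be the projector attached to an
eigenvalue of some $s\in\Sigma$. Evaluating on $1+(y-1)\epsilon$ gives
$\sum_am_a\dim\epsilon W_a=0$. So the Brauer character of $\sum_am_aW_a$ vanishes on $\Sigma$,
which is the set of all $l$-regular elements of $\Gamma_1$. Irreducible Brauer characters are
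linearly independent, so every $m_a$ is zero.
\end{proof}

\begin{thm}\label{t:arthur}
Let $1\leq h\leq d$, and let $\sigma$ be an irreducible $\bar k$-representation of $\Gal_F$.
\begin{enumerate}
\item If $\sigma$ is a subquotient of $H^{d-h}(X_{I,\bar\eta},\overline V)_\m\otimes\bar k$,
then $\sigma\oplus\sigma(-1)\oplus\cdots\oplus\sigma(1-h)$ is a direct summand of $\rb$.
\item If $\sigma$ is a subquotient of $H^{d-2+h}(X_{I,\bar\eta},\overline V)_\m\otimes\bar k$,
then $\sigma\oplus\sigma(1)\oplus\cdots\oplus\sigma(h-1)$ is a direct summand of $\rb$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $W$ be a constituent of $\sigma|_{\Gamma_1}$, and let $\Gamma_W\subset\Gamma$ be its
stabilizer. Let $o$ be the order of $\omega(\Gamma_W)$. The group $\Gamma_W/\Gamma_1$ has a
normal $l$-subgroup with cyclic quotient of order $o$, prime to $l$. Hence
$H^2(\Gamma_W/\Gamma_1,\bar k^\times)=0$, and the irreducible representations of
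$\Gamma_W/\Gamma_1$ are the powers of $\omega$.

By Clifford theory, $W$ extends to a representation $\widetilde W$ of $\Gamma_W$ with
$\sigma=\operatorname{Ind}_{\Gamma_W}^\Gamma\widetilde W$. The irreducible representations of
$\Gamma$ that contain $W$ are the $\sigma(j)$ with $j\in\Z/o$. They are pairwise
non-isomorphic, and the $W$-isotypic part of $\sigma(j)$ is $\widetilde W\otimes\omega^j$. Let
$m_j$ be the multiplicity of $\sigma(j)$ in $\rb$. We must show that
\begin{equation}\label{e:mult}
m_j\geq\#\{c:\ 0\leq c<h,\ -c\equiv j\bmod o\}.
\end{equation}

Choose $g\in\Gamma_W$ with $\omega(g)$ of order $o$. Choose $y\in\mathbf G$ such that $z=yg$
normalizes a Borel subgroup of $\mathbf G$ and a maximal torus in it. Let $\nu_0$ be the sum of
the positive coroots. Let $\nu_W$ be the cocharacter that acts by scalars of weight one on $W$
and trivially on the other $W_a$. It takes values in $\mathbf G$ by Lemma \ref{l:group}. Both
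cocharacters commute with $z$.

Put $\nu=\nu_0+n'\nu_W$ with $n'$ large. The largest weight $\mu$ of $\nu$ on
$\bigoplus_aW_a$ then occurs only on the highest weight line of $W$. Let $\beta\neq0$ be the
eigenvalue of $z$ on this line in $\widetilde W$.

For $t\in\bar k^\times$, the element $\nu(t)z$ has the eigenvalue $t^\mu\beta$ on $\sigma$. Its
eigenvalues on the weight $\mu$ part of $\rb$ are the $t^\mu\beta\,\omega(g)^j$, with
multiplicities $m_j$. Its other eigenvalues on $\rb$ have the form $t^{\mu'}\beta'$, with
$\mu'<\mu$ and $\beta'$ independent of $t$. For all but finitely many $t$, none of these lies
in the finite set $t^\mu\beta\,\omega(g)^\Z$. Fix such a $t$.

On semisimple representations, $\nu(t)z$ acts as some product $z_1\cdots z_mg$ with
$z_j\in\bar k[s_j]$ and $s_j\in\Sigma$. By Proposition \ref{p:key}, its characteristic
polynomial on $\rb$ is divisible by $\prod_{c<h}(X-t^\mu\beta\,\omega(g)^{-c})$. This proves
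\eqref{e:mult}.

(2) By Poincar\'e duality, $\sigma^\vee(1-d)$ occurs in
$H^{d-h}(X_{I,\bar\eta},\overline V{}^\vee)_{\m^\vee}\otimes\bar k$. Here $\m^\vee$ is the image
of $\m$ under inversion of double cosets. This inversion replaces each root $x$ of $P_v$ by
$q_v^{d-1}/x$, so $\overline\rho_{\m^\vee}=\rb^\vee(1-d)$. Now apply (1) and dualize.
\end{proof}

Let $\sigma$ be an irreducible subquotient of the torsion of $H^j(X_{I,\bar\eta},V)_\m$. It
occurs in both the kernel and the cokernel of $\lambda$ on this torsion. So it occurs in
$H^{j-1}(X_{I,\bar\eta},\overline V)_\m$ and in $H^j(X_{I,\bar\eta},\overline V)_\m$. Taking
$j=d-1-i$ and $h=i+2$ proves part (1) of the main theorem.

\section{Automorphic congruences}\label{s:cong}

Fix $v\in\Spl(I)$. In this section cohomology has coefficients in $V$, and $\mathcal T^j$ is
the torsion of $H^j(X_{I,\bar\eta},V)$. By the description of the strata as zero schemes, the
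cycle class of $X^{\geq r}$ is
\[
\eta_r=(q_v-1)(q_v^2-1)\cdots(q_v^{r-1}-1)\;c_1(\mathcal L)^{r-1}.
\]

Over $\overline F$, the line bundle $\mathcal L^\vee$ is obtained by Morita equivalence from
the part of the Lie algebra of the universal abelian scheme on which $F$ acts through the
structure map. This part is defined over $F$ and is equivariant under isogenies. Hence
$c_1(\mathcal L)\in H^2(X_{I,\bar\eta},\Z_l(1))$ is fixed by $\Gal_F$, and the cup product with
$\eta_r$ is $\T[\Gal_F]$-linear.

\begin{lemma}\label{l:lef}
Let $2\leq r\leq d$. As modules over $\T^v[\Frob_v]$:
\begin{enumerate}
\item the kernel of $\eta_r:\mathcal T^{d-r+1}\to\mathcal T^{d+r-1}(r-1)$ is a quotient of a
stable lattice in $\mathcal V_r$;
\item the cokernel of $\eta_r:\mathcal T^{d-r}\to\mathcal T^{d+r-2}(r-1)$ is a quotient of a
stable lattice in $\mathcal V'_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
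Put $n=d-r$, $Y=X^{\geq r}$, $Z=X^{\geq r-1}$ and $U=Z\setminus Y$. The variety $U$ is smooth
and affine of dimension $n+1$. So $H^j(U)=0$ for $j>n+1$, the group $H_c^j(U)$ vanishes for
$j\leq n$, and $H_c^{n+1}(U)$ is torsion free. This has two consequences.
\begin{itemize}
\item The restriction $H^j(Z)\to H^j(Y)$ is bijective for $j<n$. It is injective with torsion
free cokernel for $j=n$.
\item The Gysin map $H^j(Y)\to H^{j+2}(Z)(1)$ is bijective for $j>n$ and surjective for $j=n$.
\end{itemize}
The same holds for every pair of consecutive strata. The cup product with $\eta_r$ is the
restriction to $Y$ followed by the Gysin map. So the two maps of the lemma are identified with
\[
H^{n+1}(Z)_{tor}\to H^{n+1}(Y)_{tor}\qquad\text{and}\qquad
H^n(Y)_{tor}\to H^{n+2}(Z)(1)_{tor}.
\]

The kernel of the first map is the torsion of $H_c^{n+1}(U)/\mathcal M$, where
$\mathcal M=H^n(Y)/H^n(Z)$. It is a quotient of the saturation of $\mathcal M$ in
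$H_c^{n+1}(U)$, which is a lattice in $\mathcal V_r$.

Let $\mathcal K\subset H^n(Y)$ be the inverse image of $H^{n+2}(Z)(1)_{tor}$. The cokernel of
the second map is a quotient of $\mathcal K/H^n(Y)_{tor}$, which is a lattice in
$\mathcal V'_r$.
\end{proof}

\begin{proof}[Proof of parts (2) and (3) of the main theorem]
Suppose that some twist $\sigma(a)$ occurs in the localization at $\m$ of the kernel or the
cokernel in Lemma \ref{l:lef}. Then the maximal ideal
$(\m\cap\T^v,\ \Frob_v-q_v^{-a}\alpha)$ lies in the support of a lattice in $\mathcal V_r$ or
$\mathcal V'_r$. It therefore lifts to a system of eigenvalues in characteristic zero.
Proposition \ref{p:char0} gives a $\xi$-cohomological $\Pi$, of level $I$ and congruent to $\m$
outside $v$, which is of type $(r,\beta)$ at $v$ with $\beta\equiv q_v^{-a}\alpha$.

Put $h=i+2$, so that $\sigma$ occurs in $\mathcal T^{d-h+1}_\m$. As $\mathcal T^0=0$, we have
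$h\leq d$. There are three possibilities.
\begin{itemize}
\item If $\sigma$ occurs in the kernel of $\eta_h$, we obtain $r=h$ and $a=0$.
\item Otherwise $\sigma$ occurs in $\mathcal T^{d+h-1}_\m(h-1)$. Then $h+1\leq d$, and
$\sigma(1)$ occurs in the target of
$\eta_{h+1}:\mathcal T_\m^{d-h-1}\to\mathcal T_\m^{d+h-1}(h)$. If it occurs in the cokernel, we
obtain $r=h+1$ and $a=1$.
\item Otherwise $\sigma(1)$ occurs in $\mathcal T_\m^{d-h-1}$, and we start again with
$(\sigma(1),h+2)$ in place of $(\sigma,h)$.
\end{itemize}
The process stops, and it gives $a=\lceil(r-i-2)/2\rceil$. This proves (2).

For (3), we show that the first possibility holds at the first step. In case (iii) the target
of $\eta_h$ is zero. In case (ii) the class $\eta_h$ is divisible by $l$, so it kills
$\mathcal T_\m^{d-h+1}[\lambda]$, in which $\sigma$ occurs.

In case (i), suppose that the first possibility fails. Then $\sigma(1-h)$ occurs in
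$\mathcal T^{d+h-1}_\m$, and hence in $H^{d+h-1}(X_{I,\bar\eta},\overline V)_\m$. Theorem
\ref{t:arthur}(2), with $h+1$ in place of $h$, shows that
$\sigma(1-h)\oplus\cdots\oplus\sigma\oplus\sigma(1)$ is a direct summand of $\rb$. So
$\sigma(1)$ is a constituent of $\tau$, contrary to (i).
\end{proof}

\noindent\textit{Example.} We return to the torsion classes in regular weight studied in
\cite[\S3]{Boy}. Let $\Pi$ be cohomological of degeneracy depth $s\geq2$, so that
$\rho_\Pi=\varrho\oplus\cdots\oplus\varrho(1-s)$, and let $\m$ be its maximal ideal. Assume
that $\varrho$ is irreducible modulo $l$. The trivial representation, with $s=d$, is such a
$\Pi$.

Let $\xi$ be regular. Take $I$ so small that $\Pi^I\neq0$ and that the local systems for $\xi$
and for the weight of $\Pi$ are constant modulo $\lambda$. Since $\Pi$ contributes in degree
$d-s$ \cite[Theorem 4.3.1]{Boy10}, we have $H^{d-s}(X_{I,\bar\eta},\overline V)_\m\neq0$. As
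$\rb$ has only $s$ constituents, Theorem \ref{t:arthur} shows that the modulo $l$ cohomology
vanishes in all lower degrees. So $H^{d-s}(X_{I,\bar\eta},V)_\m$ is torsion free, and hence
zero because $\xi$ is regular.

It follows that $H^{d-s+1}(X_{I,\bar\eta},V)_\m$ has torsion. Here $i=s-2$ and $\tau=0$. So the
length $i+2$ in part (1) of the main theorem cannot be increased.

\end{document}
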